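\documentclass[11pt,a4paper,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide,url}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem*{Conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{Remark}[Th]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\vep}{\varepsilon}

\title{Divisors of binomial coefficients and a conjecture of Schinzel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Schinzel's conjecture that, for every sufficiently large $k$ which is not a prime power, there is $n$ such that none of $n,n-1,\ldots,n-k+1$ divides $\binom nk$. In fact, for each such $k$, infinitely many of the coefficients $\binom nk$ have no divisor in $(n/2,n]$, and the constant $1/2$ is optimal. We also show that for a typical $k$ the interval can be enlarged to $(n/k^{\theta},n]$, which is optimal up to the value of $\theta$.
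\end{abstract}

\section{Introduction}
\subsection{Background and motivation}
This paper concerns the divisors of $\binom nk$ which lie just below $n$. Throughout, $k\ge2$ and $n\ge 2k$. Let $\Delta(n,k)$ be the largest divisor of $\binom nk$ not exceeding $n$, and set
$$
c(k):=\liminf_{n\to\infty}\frac{\Delta(n,k)}{n}.
$$
The identities $k\binom nk=n\binom{n-1}{k-1}=(n-k+1)\binom n{k-1}$ show that
\begin{equation}\label{e:two}
\frac{n}{\gcd(n,k)}\quad\text{and}\quad\frac{n-k+1}{\gcd(n+1,k)}\quad\text{both divide }\binom nk.
\end{equation}
The two denominators are coprime divisors of $k$. Hence, if $k$ is a prime power, one of $n$ and $n-k+1$ divides $\binom nk$. For general $k$, the same observation gives
\begin{equation}\label{e:lower}
c(k)\ge k^{-1/2}\qquad\text{and}\qquad c(k)\ge p^a/k\ \text{ whenever } p^a\,\|\,k,\ p\text{ prime}.
\end{equation}

Erd\H{o}s asked whether one of $n,n-1,\ldots,n-k+1$ always divides $\binom nk$. In 1958, Schinzel \cite{Sch} gave the counterexample $\binom{99215}{15}$. His paper also contains an argument of Erd\H{o}s producing counterexamples for infinitely many $k$. Schinzel expected the prime powers to be essentially the only exceptions, see \cite[B34]{Gu} and \cite{Bl}.

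\begin{Conj}[Schinzel]
For every sufficiently large $k$ which is not a prime power, there is $n\ge2k$ such that none of $n,n-1,\ldots,n-k+1$ divides $\binom nk$.
\end{Conj}

Later, Erd\H{o}s and Graham \cite{Er-Gr} asked whether at least $\Delta(n,k)>cn$ with an absolute $c>0$. A negative answer was obtained recently by Bui, Naprienko, Pratt and Zaharescu \cite{BNPZ}. For each large $K$, they find $k\in(K/2,K]$ and coefficients $\binom nk$ with
\begin{equation}\label{e:bnpz}
\Delta(n,k)\le \frac{241\log\log k}{\log k}\,n,
\end{equation}
and they ask for the optimal dependence on $k$ in the covering problem behind this bound. Their values of $k$ are selected by averaging over the multiples of a large auxiliary prime. In Schinzel's conjecture, by contrast, $k$ is given, and we have no control over the factorizations of $k,k-1,k-2,\ldots$

\subsection{The results}
Our first result is that the conjecture holds.

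\begin{Th}\label{t:schinzel}
There is an effectively computable $k_0$ with the following property. If $k\ge k_0$ is not a prime power, then there is an infinite arithmetic progression of integers $n$ for which none of $n,n-1,\ldots,n-k+1$ divides $\binom nk$.
\end{Th}

For the same values of $k$, a much longer interval can be kept free of divisors.

\begin{Th}\label{t:half}
Assume that $k\ge k_0$ is not a prime power. Then, for all large $x$, there are $\gg_k x/(\log x)^k$ integers $n\in(x,2x]$ such that $\binom nk$ has no divisor in $(n/2,n]$.
\end{Th}

The constant $1/2$ cannot be lowered, since \eqref{e:lower} gives $c(2p^a)\ge1/2$. Together with \eqref{e:two}, we obtain a characterization of the large prime powers.

\begin{Cor}\label{c:char}
Let $k\ge k_0$. Then $c(k)=1$ if $k$ is a prime power, and $c(k)\le1/2$ otherwise. Moreover, $c(k)=1/2$ if $k$ is twice a power of an odd prime.
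\end{Cor}

For most $k$, the logarithmic saving in \eqref{e:bnpz} can be replaced by a power.\footnote{The improvement concerns the dependence on $k$. We always fix $k$ and let $n\to\infty$, whereas \cite{BNPZ} allows $k$ to be as large as a constant times $(\log\log n)^{1/2}$.}

\begin{Th}\label{t:typical}
For each $\vep>0$ there is $\theta>0$ such that $c(k)\le k^{-\theta}$ for all $k$ outside a set of upper density at most $\vep$.
\end{Th}

In view of \eqref{e:lower}, this answers the question from \cite{BNPZ} up to the value of the exponent. The exponent has to depend on $\vep$. Indeed, for any $\theta>0$, a positive proportion of integers $k$ have a prime factor exceeding $k^{1-\theta}$, and then $c(k)>k^{-\theta}$.

As in \cite{Sch} and \cite{BNPZ}, the Chinese Remainder Theorem reduces our task to covering $[1,k]$ by residue classes of a restricted kind, one for each prime. The zero classes cover everything but $1$. Changing the class of a prime in order to cover $1$ uncovers other integers, which force further changes. Three devices used below come from earlier work. Keeping the zero class for most primes, and covering a small $j$ by a prime factor of an integer in $(k-j,k]$, are as in \cite{BNPZ}. The use of one auxiliary prime to release many large primes is due to Erd\H{o}s \cite[p.~203]{Sch}.

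The new ingredient is Lemma~\ref{l:choice}. It assigns a mass to the uncovered integers and shows that, whatever $k$ is, an integer can be covered at the price of uncovering at most half of its mass. The total mass therefore stays bounded. The passage from covers to Theorems~\ref{t:half} and~\ref{t:typical} follows the strategy of \cite{BNPZ}, which combines a sieve with short Kloosterman sums. We need it for an arbitrary cover, and since it simplifies considerably for fixed $k$, we give a complete proof in Section~\ref{s:div}. The classical results that we quote are stated in the Appendix.

\section{Basic facts on covers by short classes}\label{s:facts}
\subsection{Short classes, holes and depth}
Given a prime $\ell\le k$, let $t_\ell\in[0,\ell)$ be the remainder of $k$ modulo $\ell$. Thus $k-t_\ell$ is the largest multiple of $\ell$ in $[1,k]$. The classes of $1,\ldots,t_\ell$ modulo $\ell$ have $\lfloor k/\ell\rfloor+1$ elements in $[1,k]$. The other classes have $\lfloor k/\ell\rfloor$ elements there, and we call them {\em short}.

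For a set $S$ of primes, $\langle S\rangle$ denotes the set of positive integers, including $1$, all of whose prime factors are in $S$. For $B\ge2$, set
$$
H_B(S):=\{ms:\ 1\le m<B,\ s\in\langle S\rangle\}\cap[1,k].
$$
The elements of $H_B(S)$ are called the {\em holes} of $S$. They are the integers in $[1,k]$ whose largest divisor coprime to all primes of $S$ is less than $B$. When primes are added to $S$, each new hole is divisible by one of the added primes.

By a {\em cover of weight $B$} for $k$ we mean a set $S\subset[B,k]$ of primes, together with a short class $b_\ell$ modulo each $\ell\in S$, such that these classes cover $H_B(S)$. The following reduction goes back to \cite{Sch}, and its weighted form to \cite{BNPZ}.

\begin{Lemma}\label{l:crt}
Assume that $k$ has a cover of weight $B$. Then there is a class $n_0$ modulo an integer $M$ composed of primes $\le k$ such that, for all $n\equiv n_0\pmod M$:
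\begin{enumerate}
\item[(a)] $\binom nk$ has no prime factor $\le k$;
\item[(b)] $\gcd\big(n-i,\binom nk\big)\le (n-i)/B$ for $0\le i<k$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $\ell\in S$ take the representative $b_\ell\in(t_\ell,\ell]$, and for the other primes $\ell\le k$ put $b_\ell=\ell$. Let $\ell^{e_\ell}$ be the least power of $\ell$ exceeding $k$, and require that
$$
n+1\equiv b_\ell-\ell\pmod{\ell^{e_\ell}}\qquad\text{for all primes }\ell\le k.
$$
In base $\ell$, the last digit of $n$ is $b_\ell-1\ge t_\ell$ and the next $e_\ell-1$ digits equal $\ell-1$. So (a) follows from Lucas' theorem.

Let $j=i+1$. If $j$ is a hole, then $j\equiv b_\ell\pmod\ell$ for some $\ell\in S$, whence $\ell\mid n-i$. Otherwise, let $g\ge B$ be the largest divisor of $j$ coprime to all primes of $S$. Then $g\mid n+1$, whence $g\mid n-i$. In both cases $n-i$ has a divisor $\ge B$ composed of primes $\le k$, and (b) follows from~(a).
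\end{proof}

\begin{Remark}
Schinzel's example corresponds to $k=15$, $S=\{5,7,11\}$ and $b_5=1$, $b_7=5$, $b_{11}=7$. Here $H_2(S)=\{1,5,7,11\}$.
\end{Remark}

The {\em depth} of $j\in[1,k]$ is $\delta(j):=\min(j,k+1-j)$.

\begin{Lemma}\label{l:depth}
Let $\ell\le k$ be a prime.
\begin{enumerate}
\item[(a)] If $t_\ell<\delta(j)\le\ell$, then the class of $j$ modulo $\ell$ is short.
\item[(b)] If $k-t_\ell\notin H_B(S)$, then each element of $H_B(S)$ divisible by $\ell$ has depth at least $\ell$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (a) is clear if $j=\delta(j)$, and the reflection $j\mapsto k+1-j$ maps short classes to short classes. In (b), such an element $j$ satisfies $\ell\le j\le k-t_\ell-\ell$.
\end{proof}

\subsection{Covering the deep holes}
From now on,
$$
Y:=\lfloor k^{9/10}\rfloor .
$$
We call a prime $r\in[k^{4/5}/5,k^{4/5}]$ {\em auxiliary} if some short class modulo $r$ contains at least $k^{1/11}$ primes from $(k-Y,k]$. Such a class will be called {\em rich}.

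\begin{Lemma}\label{l:aux}
Let $k$ be large and let $v\in[k^{1/5},4k^{1/5}]$ be an integer. Then there are at least $k^{1/2}$ auxiliary primes $r$ with $k-t_r=vr$.
\end{Lemma}

\begin{proof}
By \eqref{NT:ingham}, the interval $(k/v-(k/v)^{2/3},k/v]$ contains at least $k^{1/2}$ primes. Each such prime $r$ lies in $[k^{4/5}/5,k^{4/5}]$ and satisfies
$$
0\le k-vr\le k^{2/3}v^{1/3}\le 2k^{11/15}<r.
$$
Hence $t_r=k-vr$. The classes which are not short contain at most $t_r(Y/r+1)\ll Yk^{-1/15}$ integers of $(k-Y,k]$. By \eqref{NT:ingham} again, this interval contains at least $Y/(2\log k)$ primes. So some short class contains at least $Y/(3r\log k)\ge k^{1/11}$ of them.
\end{proof}

\begin{Lemma}\label{l:complete}
Let $k$ be large, $2\le B\le k/2$, and let $S\subset[B,k]$ be a set of primes with $|H_B(S)|\le\frac12k^{1/11}$. Assume that short classes $b_\ell$, $\ell\in S$, cover all holes of depth at most $Y$, and that one of them is a rich class of an auxiliary prime. Then $k$ has a cover of weight $B$.
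\end{Lemma}

\begin{proof}
Since $S\subset H_B(S)$, the rich class contains at least $|H_B(S)|$ primes $\ell\in(k-Y,k]$ outside $S$. Assign distinct such primes to the holes $j$ of depth greater than $Y$, add them to $S$, and let $b_\ell$ be the class of the corresponding $j$. This class is short by Lemma~\ref{l:depth}(a), as $t_\ell=k-\ell<Y<\delta(j)\le\ell$. Since $2\ell>k$, the only new holes are the added primes themselves, and they lie in the rich class.
\end{proof}

\section{Covers for all large $k$. Proof of Theorem~\ref{t:schinzel}}\label{s:all}
In this section $B=2$, all sets $S$ consist of odd primes, and we write $H(S)=H_2(S)=\langle S\rangle\cap[1,k]$. All holes are odd, so Lemma~\ref{l:depth}(b) applies whenever $k-t_\ell$ is even.

Fix $\alpha=1/12$. For $\beta>0$, set
$$
Z_\beta(S):=\sum_{s\in\langle S\rangle}s^{-\beta}=\prod_{q\in S}(1-q^{-\beta})^{-1},
$$
and let
$$
U(S):=\sum_{j\in H(S),\ j>k/2}\delta(j)^{-\alpha},\qquad \Phi(S):=Z_\alpha(S)+U(S).
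$$
Since $\delta(j)=j$ for $j\le k/2$, we have
\begin{equation}\label{e:mass}
\sum_{j\in H(S)}\delta(j)^{-\alpha}\le\Phi(S),\qquad\text{and so}\qquad |H(S)|\le\Phi(S)k^{\alpha}.
\end{equation}

\subsection{The choice of one prime}
\begin{Lemma}\label{l:sat}
Let $J$ be the set of those $j\in[1,k-1]$ which have a divisor $d\in\langle S\rangle$ with $d\ge k+1-j$. Then, for each $\beta>0$,
$$
\sum_{j\in J}(k+1-j)^{-\beta}\le|S|\,Z_\beta(S).
$$
\end{Lemma}

\begin{proof}
Given $j\in J$, take the least such divisor $d$. As $d\ge2$, we can write $d=qd'$ with $q\in S$, and $d'<k+1-j$ by minimality. Since $k-j<d$, the number $j$ is the largest multiple of $d$ in $[1,k]$. Thus the pair $(q,d')\in S\times\langle S\rangle$ determines $j$, and $(k+1-j)^{-\beta}\le (d')^{-\beta}$.
\end{proof}

\begin{Lemma}\label{l:choice}
There is an absolute constant $T$ with the following property. Let $\delta$ be an integer with $T\le\delta\le Y$, and assume that $|S|\le\sqrt\delta$ and $\Phi(S)\le28$. Then there is a prime $\ell\notin S$ such that $t_\ell<\delta<\ell\le k$, the number $k-t_\ell$ is even, and
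\begin{equation}\label{e:half}
\Phi(S\cup\{\ell\})\le\Phi(S)+\tfrac12\delta^{-\alpha}.
\end{equation}
\end{Lemma}

\begin{proof}
Let $C=113^{12}$. Fix a product $W$ of primes for which $\rho:=\varphi(W)/W$ satisfies
\begin{equation}\label{e:rho}
56(50\rho)^{\alpha}\le\tfrac18 .
\end{equation}
We take $T>W$ large in terms of these constants. Note that $k\ge\delta\ge T$.

We first produce many candidates for $\ell$, by Erd\H{o}s' method for the Sylvester--Schur theorem \cite{Er}. Put $k'=\lfloor k/2\rfloor$ and $h=\lfloor\delta/2\rfloor$. Then $\binom{k'}h\ge(k'/h)^h\ge k^{h/11}$, while each prime power dividing $\binom{k'}h$ is at most $k'$. So $\binom{k'}h$ has at least $h/11$ distinct prime factors. Let $\cL$ be the set of those which exceed $C\delta$ and are not in $S$. As $\pi(C\delta)=o(\delta)$,
\begin{equation}\label{e:N}
N:=|\cL|\ge\frac h{11}-\pi(C\delta)-\sqrt\delta\ge\frac{\delta}{25}.
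\end{equation}
Each $\ell\in\cL$ divides one of the numbers $2(k'-i)$, $0\le i<h$, all of which lie in $(k-\delta,k]$. Hence $t_\ell<\delta$ and $k-t_\ell$ is even. Moreover,
\begin{equation}\label{e:Zinc}
Z_\alpha(S\cup\{\ell\})-Z_\alpha(S)=\frac{Z_\alpha(S)}{\ell^\alpha-1}\le\frac{28}{113\delta^\alpha-1}\le\frac14\delta^{-\alpha}.
\end{equation}

It remains to bound the increment of $U$, which we do on average over $\cL$. We have
$$
\Sigma:=\sum_{\ell\in\cL}\big(U(S\cup\{\ell\})-U(S)\big)=\sum_j(k+1-j)^{-\alpha},
$$
where $j$ runs over the integers in $(k/2,k]$ of the form $j=\ell^as$ with $\ell\in\cL$, $a\ge1$, $s\in\langle S\rangle$. Each such $j$ is counted only once, because $\ell$ is its only prime factor outside $S$. Also $j\ne k$, by Lemma~\ref{l:depth}(b).

By Lemma~\ref{l:sat}, the terms with $s\ge k+1-j$ contribute at most $|S|Z_\alpha(S)$.

Now fix $s$ and consider the terms with $s<k+1-j$. There are at most $N$ of them, as each $\ell$ admits at most one $a$. Write
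$$
k+1-j=sy,\qquad y=\frac{k+1}s-\ell^a>1,
$$
and list the values of $y$ as $y_1<y_2<\cdots$. The integers $\ell^a$ are coprime to $W$, and an interval of length $y$ contains at most $\rho y+W$ such integers. Therefore $i\le\rho y_i+W$, which gives $y_i\ge i/(2\rho)$ for $i\ge2W$. So the terms belonging to $s$ contribute at most
$$
s^{-\alpha}\Big(2W+(2\rho)^\alpha\sum_{i\le N}i^{-\alpha}\Big)\le s^{-\alpha}\big(2W+2(2\rho)^\alpha N^{1-\alpha}\big).
$$
Summing over $s\in\langle S\rangle$ and using \eqref{e:N} and \eqref{e:rho}, we obtain
$$
\frac\Sigma N\le 28\cdot25\,\frac{\sqrt\delta+2W}{\delta}+56(50\rho)^\alpha\delta^{-\alpha}\le\frac14\delta^{-\alpha},
$$
provided that $T$ is large. In view of \eqref{e:Zinc}, some $\ell\in\cL$ satisfies \eqref{e:half}.
\end{proof}

From now on $T$ is a fixed integer for which Lemma~\ref{l:choice} holds, and so large that
\begin{equation}\label{e:T}
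2+\log\delta+28\delta^{\alpha}\le\sqrt\delta\qquad\text{for all }\delta\ge T.
\end{equation}

\subsection{The holes of bounded depth}
The next lemma is the only place where we use that $k$ is not a prime power. By $P^+(m)$ we denote the largest prime factor of $m$.

\begin{Lemma}\label{l:start}
Assume that $k$ is large and is not a prime power. Then there is a set $S_0$ of odd primes $\le k$ with
$$
|S_0|\le2+\log T,\qquad\Phi(S_0)\le14,
$$
and there are short classes $b_\ell$, $\ell\in S_0$, which cover all holes of $S_0$ of depth less than $T$. One of these classes is a rich class of an auxiliary prime.
\end{Lemma}

\begin{proof}
Let $R>T$ be a constant, to be chosen in terms of $T$, and let $k$ be large in terms of $R$. Put $p=P^+(k)\ge3$ and $b_p=1$. This class is short, since $t_p=0$. We first find a set $E$ of primes whose classes cover the other powers of $p$ of depth less than $T$.

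Suppose that $p\ge T$. As $k$ is not a power of $p$, Lemma~\ref{l:depth}(b) shows that there are no such powers. We set $E=\emptyset$.

Suppose that $p<T$. Then $P^+(k)\le R$, so \eqref{NT:tijdeman} yields
$$
P^+(k-u)>R\qquad\text{for }1\le u<T.
$$
In particular, there is no power of $p$ in $(k-T,k]$, and we only have to cover the powers $p^e<T$, $e\ge1$. Choose $u_e\in\{p^e-2,p^e-1\}$ with $k-u_e$ even, and let $\ell_e=P^+(k-u_e)>R$. The numbers $u_e\in[1,T)$ are distinct and $t_{\ell_e}=u_e$, so the primes $\ell_e$ are distinct. By Lemma~\ref{l:depth}(a), the class of $p^e$ modulo $\ell_e$ is short. We take it as $b_{\ell_e}$ and let $E$ be the set of all $\ell_e$. Then $|E|\le\log T$.

In either case, apply Lemma~\ref{l:aux} with an even $v$ to obtain an auxiliary prime $r\notin E\cup\{p\}$, $r>R$. Let $b_r$ be a rich class, and put $S_0=\{p,r\}\cup E$. For each $\ell\in E\cup\{r\}$, we have $\ell>R$ and $k-t_\ell$ is even. By Lemma~\ref{l:depth}(b), all holes of $S_0$ other than the powers of $p$ have depth greater than $R$. Hence all holes of depth less than $T$ are covered.

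Finally, we estimate $\Phi(S_0)$. At most one power of $p$ lies in $(k/2,k]$. Each other hole $j>k/2$ satisfies $j\ge k+1-j>R$, so it belongs to the set $J$ of Lemma~\ref{l:sat}. Applying that lemma with $\beta=\alpha/2$, we get
$$
\Phi(S_0)\le(1-3^{-\alpha})^{-1}(1-R^{-\alpha})^{-|S_0|}+1+R^{-\alpha/2}|S_0|(1-3^{-\alpha/2})^{-|S_0|}.
$$
Since $(1-3^{-\alpha})^{-1}<12$ and $|S_0|\le2+\log T$, this is at most $14$ when $R$ is large in terms of $T$.
\end{proof}

\subsection{The iteration}
\begin{Prop}\label{p:two}
There is an effectively computable $k_0$ such that each $k\ge k_0$ which is not a prime power has a cover of weight $2$.
\end{Prop}

\begin{proof}
Start with $S_0$ and the classes given by Lemma~\ref{l:start}. We construct sets $S_\nu=S_0\cup\{\ell_1,\ldots,\ell_\nu\}$ and distinct holes $j_1,\ldots,j_\nu\in H(S_\nu)$ such that:
\begin{enumerate}
\item[(i)$_\nu$] for $i\le\nu$, the class of $j_i$ modulo $\ell_i$ is short, and it is taken as $b_{\ell_i}$;
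\item[(ii)$_\nu$] each uncovered hole of $S_\nu$ has depth at least $\max(T,\delta(j_1),\ldots,\delta(j_\nu))$;
\item[(iii)$_\nu$] $\Phi(S_\nu)\le14+\frac12\sum_{i\le\nu}\delta(j_i)^{-\alpha}$.
\end{enumerate}
These conditions hold for $\nu=0$. By \eqref{e:mass}, the sum in (iii)$_\nu$ is at most $\Phi(S_\nu)$. Hence
\begin{equation}\label{e:28}
\sum_{i\le\nu}\delta(j_i)^{-\alpha}\le\Phi(S_\nu)\le28.
\end{equation}

Assume that $S_\nu$ has an uncovered hole of depth at most $Y$. Let $j_{\nu+1}$ be one of least depth, and denote this depth by $\delta$. By (ii)$_\nu$ and \eqref{e:28}, we have $\delta\ge T$ and $\nu\le28\delta^\alpha$. So $|S_\nu|\le\sqrt\delta$ by \eqref{e:T}, and Lemma~\ref{l:choice} provides a prime $\ell_{\nu+1}$. Now (i)$_{\nu+1}$ follows from Lemma~\ref{l:depth}(a). By Lemma~\ref{l:depth}(b), all new holes have depth at least $\ell_{\nu+1}>\delta$, which gives (ii)$_{\nu+1}$. Condition (iii)$_{\nu+1}$ follows from \eqref{e:half}.

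Each step uses a new prime $\le k$, so the process stops. It does so at a set $S$ all of whose holes of depth at most $Y$ are covered. By \eqref{e:mass} and \eqref{e:28}, $|H(S)|\le28k^{1/12}\le\frac12k^{1/11}$, and Lemma~\ref{l:complete} applies. All the estimates used, including \eqref{NT:ingham} and \eqref{NT:tijdeman}, are effective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:schinzel}]
Combine Proposition~\ref{p:two} with Lemma~\ref{l:crt}(b).
\end{proof}

\section{Covers of polynomial weight for typical $k$}\label{s:typical}
For a typical $k$, the integers just below $k$ have enough large prime factors for the iteration to be replaced by two rounds.

\begin{Prop}\label{p:typical}
For each $\vep>0$ there is $\theta>0$ such that, for all large $K$, all but at most $\vep K$ integers $k\in(K,2K]$ have a cover of weight $(2K)^\theta$.
\end{Prop}

\begin{proof}
Fix $\lambda>0$ with $\log\frac1{3\lambda}>\max(8,32/\vep)$, and put $\theta=\lambda^2/100$, $B=(2K)^\theta$. Let $\cP$ be the set of primes in $(K^\lambda,K^{1/3}]$ and $\cQ$ the set of primes in $(2K^{9/10},K^{19/20}]$. We first discard two sets of exceptional~$k$.

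Let $N_h(k):=|\{\ell\in\cP:\ t_\ell<h\}|$ for integers $1\le h\le B$, and let
$$
\mu:=\sum_{\ell\in\cP}\frac1\ell=\log\frac1{3\lambda}+o(1).
$$
The function $k\mapsto\mathbf 1_{t_\ell<h}-h/\ell$ has period $\ell$ and mean zero, and the sum of its absolute values over a period is at most $2h$. By the Chinese Remainder Theorem, the product of two such functions with distinct primes has sum $O(h^2)$ over any interval. Hence
$$
\frac1K\sum_{K<k\le2K}(N_h(k)-h\mu)^2\le h\mu+O(h^2|\cP|^2/K)\le2h\mu .
$$
As $\mu\ge8$, Chebyshev's inequality shows that $N_h(k)<4h$ for at most $8K/(h\mu)$ values of $k$. We sum this over $h=1,2,4,\ldots$ and use that $N_h(k)$ is nondecreasing in $h$. It follows that all but at most $16K/\mu\le\vep K/2$ values of $k$ satisfy
\begin{equation}\label{e:good1}
N_j(k)\ge2j\qquad\text{for }1\le j<B.
\end{equation}

An integer $\le2K$ has at most one prime factor in $\cQ$, counted with multiplicity. So the proportion of integers in $(K,2K]$ with such a factor is $\log\frac{19}{18}+o(1)$, and $\log\frac{19}{18}>\frac1{20}$. Let $L=\lfloor K^\lambda\rfloor$, and apply \eqref{NT:MR} to the indicator of the integers with no prime factor in $\cQ$. We see that, for all but $o(K)$ values of $k$,
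\begin{equation}\label{e:good2}
\text{at least $L/20$ integers in $(k-L,k]$ have a prime factor in $\cQ$.}
\end{equation}
From now on $k$ satisfies \eqref{e:good1} and \eqref{e:good2}.

\paragraph{The first round} For each $0\le t<B$ such that $k-t$ has a prime factor in $\cP$, reserve one such factor. By \eqref{e:good1}, for each $j<B$ there are at least $j$ unreserved primes $\ell\in\cP$ with $t_\ell<j$. So we can successively choose distinct unreserved primes $\ell_j\in\cP$ with $t_{\ell_j}<j$, for $1\le j<B$. Let $b_{\ell_j}$ be the class of $j$, which is short by Lemma~\ref{l:depth}(a).

Choose a prime $v\in[k^{1/5},4k^{1/5}]$ different from all $\ell_j$. Take an auxiliary prime $r$ with $k-t_r=vr$ and a rich class $b_r$. Let $S_1$ consist of $r$ and all the $\ell_j$.

For $\ell\in S_1$, the number $k-t_\ell$ has a prime factor larger than $B$ outside $S_1$, namely $v$ or a reserved prime. So it is not a hole. By Lemma~\ref{l:depth}(b), all holes of $S_1$ other than the covered integers $j<B$ have depth greater than $K^\lambda$. An element of $\langle S_1\rangle\cap[1,k]$ is a product of at most $1+1/\lambda$ primes, whence
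\begin{equation}\label{e:few}
|H_B(S_1)|\le B(B+2)^{1+1/\lambda}\le K^{\lambda/50}.
\end{equation}

\paragraph{The second round} Write each integer from \eqref{e:good2} as $a\ell$ with $\ell\in\cQ$. Then $a\ell=k-t_\ell$, $t_\ell<L$, and
$$
L<\tfrac12K^{1/20}\le a\le K^{1/10}.
$$
Since $a$ and $\ell$ exceed $L$, distinct integers give distinct $a$ and distinct $\ell$. By \eqref{e:few}, at least $L/20-K^{\lambda/50}\ge|H_B(S_1)|$ of these primes $\ell$ have $a\notin H_B(S_1)$. Assign distinct such primes to the holes $j$ of $S_1$ with $K^\lambda<\delta(j)\le Y$, and let $b_\ell$ be the class of the corresponding $j$. It is short, because $t_\ell<\delta(j)\le Y<\ell$. Let $S_2$ be obtained by adding these primes to $S_1$.

For an added prime $\ell$, the cofactor $a$ has no prime factor in $\cQ$ and is not in $H_B(S_1)$. Hence $k-t_\ell\notin H_B(S_2)$, and by Lemma~\ref{l:depth}(b) all new holes have depth greater than $Y$. Thus all holes of $S_2$ of depth at most $Y$ are covered. Each new hole is an old one multiplied by a single added prime, so
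$$
|H_B(S_2)|\le K^{\lambda/50}(1+K^{\lambda/50})\le\tfrac12k^{1/11}.
$$
The assertion follows from Lemma~\ref{l:complete}.
\end{proof}

\section{From covers to divisors. Proofs of Theorems~\ref{t:half} and~\ref{t:typical}}\label{s:div}
Lemma~\ref{l:crt} excludes those divisors in $(n/B,n]$ which divide a single term $n-i$. We now exclude the divisors assembled from several terms. We write $e(y)=\exp(2\pi iy)$, denote by $\bar q$ the inverse of $q$ to the modulus in question, and use $\E$ for averages.

\subsection{Points on a modular hyperbola}
The exponential sum in the next lemma is treated by the $q$-analogue of van der Corput's method, see \cite{Gr-Ri}, \cite{HB}. In the present context this method was first used in \cite{BNPZ}.

\begin{Lemma}\label{l:hyp}
Fix $\eta,\gamma\in(0,1)$ and $B\ge2$, and put $\tau=\min(\gamma/4,\eta/2)$, $\sigma=2^{-1/\eta}\tau$. Let $x$ be large, and let $D\in(1,2x]$ be a square-free integer all of whose prime factors lie in $[x^\eta,Qx^{-\gamma}]$. Let $c$ and $w\le x^{\gamma/2}$ be positive integers coprime to $D$. Then each residue class of pairs $(q,v)$ modulo $w$ contains
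$$
\frac{BQ}{w^2}+O_{\eta,\gamma,B}(Qx^{-\sigma}\log x)
$$
elements of the set
$$
\cA:=\{(q,v)\in\N^2:\ q\le Q,\ v\le BD,\ qv\equiv c\!\!\pmod D\}.
$$
\end{Lemma}

\begin{proof}
Let the class be $(b,b')$. We claim that, for $h\not\equiv0\pmod D$,
\begin{equation}\label{e:kloos}
\sum_{\substack{q\le Q,\ \gcd(q,D)=1\\ q\equiv b\ (\mathrm{mod}\ w)}}e(h\bar q/D)\ll Qx^{-\sigma}.
\end{equation}
Write $D=p_0p_1\cdots p_\nu$, so that $\nu\le1/\eta$. Put $q=b+wy$, where $y$ runs over an interval $I$ of integers with
$$
|I|\ge Q/w-1\ge\tfrac12x^{\gamma/2}\max_i p_i.
$$
The summand factors as $f(y)=\prod_{i=0}^\nu f_i(y)$, where $f_i(y)=e(h_i\bar q/p_i)$ if $p_i\nmid q$, and $f_i(y)=0$ otherwise. We may assume that $p_0\nmid h_0$.

Let $J=\lfloor x^\tau\rfloor$ and let $m=(m_1,\ldots,m_\nu)$ run over $\{1,\ldots,J\}^\nu$. Then
$$
\E_{y\in I}f(y)=\Theta+O(x^{-\gamma/4}),\qquad \Theta:=\E_{y\in I}\,\E_m\, f\Big(y+\sum_{i=1}^\nu m_ip_i\Big).
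$$
For $i\ge1$, the factor coming from $f_i$ is bounded by $1$ and does not depend on $m_i$. We remove these factors by $\nu$ applications of the Cauchy--Schwarz inequality, the $i$th of which duplicates $m_i$. This gives
\begin{equation}\label{e:cs}
|\Theta|^{2^\nu}\le\E_{m^{(0)},m^{(1)}}\Big|\E_{y\in I}\prod_{\omega\in\{0,1\}^\nu}\mathcal C^{|\omega|}f_0\Big(y+\sum_{i=1}^\nu m_i^{(\omega_i)}p_i\Big)\Big|,
\end{equation}
where $\mathcal C$ is complex conjugation and $|\omega|=\sum_i\omega_i$.

The tuples with $m_i^{(0)}=m_i^{(1)}$ for some $i$ contribute $O(1/J)$. For any other tuple, the numbers $s_i=w(m_i^{(1)}-m_i^{(0)})p_i$ are nonzero modulo $p_0$. The product in \eqref{e:cs} has period $p_0$ in $y$, so the inner average differs by $O(x^{-\gamma/2})$ from the average over $\mathbb F_{p_0}$. After an affine change of variable, and apart from at most $2^\nu$ points, the product equals $e(h_0\psi(X)/p_0)$, where
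$$
\psi(X)=\sum_{\omega\in\{0,1\}^\nu}\frac{(-1)^{|\omega|}}{X+\sum_i\omega_is_i}\in\mathbb F_{p_0}(X).
$$
The expansion of $\psi$ at infinity begins with $\nu!\,s_1\cdots s_\nu X^{-\nu-1}\ne0$. So $\psi\ne0$, and by \eqref{NT:weil} the complete average is $O(p_0^{-1/2})$. Altogether $|\Theta|^{2^\nu}\ll x^{-\tau}$, and \eqref{e:kloos} follows.

Now write $v=b'+wu$, where $u$ runs over an interval $I'$ of $BD/w+O(1)$ integers. The congruence defining $\cA$ says that $\gcd(q,D)=1$ and $u\equiv\bar w(c\bar q-b')\pmod D$. So the required number is
$$
\frac1D\sum_{h=0}^{D-1}\ \sum_{u\in I'}e\big(-h(u+\bar wb')/D\big)\sum_{\substack{q\le Q,\ \gcd(q,D)=1\\ q\equiv b\ (\mathrm{mod}\ w)}}e(h\bar wc\bar q/D).
$$
For $h=0$, the sum over $q$ is $Q/w+O(Qx^{-\eta})$, and this term equals $BQ/w^2+O(Qx^{-\eta})$. For $h\ne0$, the sum over $u$ is $O(D/\min(h,D-h))$. By \eqref{e:kloos}, these terms contribute $O(Qx^{-\sigma}\log x)$.
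\end{proof}

\subsection{The sieve argument}
\begin{Prop}\label{p:div}
Assume that $k$ has a cover of weight $B$. Then, for all large $x$, there are $\gg_k x/(\log x)^k$ integers $n\in(x,2x]$ such that $\binom nk$ has no divisor in $(n/B,n]$.
\end{Prop}

\begin{proof}
We regard $k$ and $B$ as fixed. Take $n_0$ and $M$ from Lemma~\ref{l:crt}; the modulus $M$ constructed there depends only on $k$. Let $F(n)=n(n-1)\cdots(n-k+1)$, let $\kappa=\kappa(k)\ge1$ be the constant in the sieve estimate \eqref{NT:sieve}, and put $\eta=1/(4\kappa)$. Set
$$
\cN:=\{n\in(x,2x]:\ n\equiv n_0\!\!\pmod M,\ F(n)\text{ has no prime factor in }(k,x^\eta)\}.
$$
By Lemma~\ref{l:crt}(a), for $n\in\cN$ all prime factors of $\binom nk$ are at least $x^\eta$.

We apply \eqref{NT:sieve} with $X=x/M$, $g(p)=k/p$ and $z=x^\eta$. Here $|r_w|\le w$, so the remainders add up to at most $x^{1/2}$. Thus
\begin{equation}\label{e:lowerN}
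|\cN|\gg\frac x{(\log x)^k}.
\end{equation}
Next, let $m\le2x^{1-\eta}$ be a prime $\ge x^\eta$, or a product of two distinct such primes. The condition $m\mid F(n)$ places $n$ in at most $k^2$ classes modulo $m$. Sifting each of them, with $X=x/m$ and $z=x^{\eta/(4\kappa)}$, we obtain
\begin{equation}\label{e:upperN}
|\{n\in\cN:\ m\mid F(n)\}|\ll\frac x{m(\log x)^k}.
\end{equation}

\paragraph{Removing close prime factors} Given $\gamma\in(0,1/4)$, we discard those $n\in\cN$ for which $F(n)$ is divisible by one of the following:
\begin{enumerate}
\item[(1)] the square of a prime $\ge x^\eta$;
\item[(2)] a prime in $[x^{1/2-\gamma},2x^{1/2}]$;
\item[(3)] a product $qq'\le2x^{1-\eta}$ of primes with $x^\eta\le q'<q\le q'x^\gamma$.
\end{enumerate}
In case (1), the square divides a single factor $n-i$, so this case accounts for $O(x^{1-\eta})$ integers. By \eqref{e:upperN} and Mertens' theorem, cases (2) and (3) account for $O(\gamma x/(\log x)^k)$ integers when $x$ is large, with an implied constant independent of $\gamma$. We fix $\gamma$ so small, in terms of $k$, that at least half of $\cN$ remains.

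\paragraph{The shape of a divisor} Suppose that $n$ remains and that $\binom nk$ has a divisor $d\in(n/B,n]$. Then $d$ is square-free. Let $q=P^+(d)$, let $i\in[0,k)$ be such that $q\mid n-i$, and write
$$
d=qaD,\qquad qa=\gcd(d,n-i),\qquad n-i=qav .
$$
Lemma~\ref{l:crt}(b) shows that $D>1$. Let $q'=P^+(D)<q$. We claim that
\begin{equation}\label{e:gap}
q'\le qx^{-\gamma}.
\end{equation}
Assume the contrary. If $d\ne qq'$, then $qq'\le2x^{1-\eta}$ and we are in case (3). If $d=qq'$, then $x^{1-2\gamma}\le dx^{-\gamma}\le (q')^2\le2x$ and we are in case (2). This proves \eqref{e:gap}.

Put $Q=2x/(aD)$. Then $q\le Q$, so all prime factors of $D$ lie in $[x^\eta,Qx^{-\gamma}]$. Also $v=(n-i)D/d<BD$. As $D\mid F(n)$ and $D$ has $O(1)$ prime factors, there are $O(1)$ possibilities for $n$ modulo $D$. Since $D$ is coprime to $n-i$, it follows that $qv\equiv c\pmod D$, where $c$ is one of $O(1)$ reduced classes determined by $i$, $a$ and $D$.

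In summary, $n=aqv+i$, where $(q,v)$ belongs to the set $\cA$ of Lemma~\ref{l:hyp}, and the number
$$
G(q,v):=q\,F(aqv+i)
$$
has no prime factor in $(k,x^\eta)$.

\paragraph{Counting} Fix $i,a,D,c$. Take $\sigma$ from Lemma~\ref{l:hyp}, and sift the values $G(q,v)$, $(q,v)\in\cA$, with $X=BQ$ and $z=x^{\sigma/(4\kappa)}$. A prime $p\in(k,z)$ does not divide $aD$, and $G$ is nonzero at exactly $(p-1)(p-k)$ points of $\mathbb F_p^2$. Hence
$$
1-g(p)=\Big(1-\frac1p\Big)\Big(1-\frac kp\Big).
$$
For $w\le z^\kappa=x^{\sigma/4}$, Lemma~\ref{l:hyp} gives $r_w\ll w^2Qx^{-\sigma}\log x$. By \eqref{NT:sieve}, the number of surviving pairs is
$$
\ll\frac Q{(\log x)^{k+1}}+Qx^{-\sigma/4}\log x\ll\frac x{aD(\log x)^{k+1}}.
$$
Both $a$ and $D$ are square-free and composed of primes in $[x^\eta,2x]$, so
$$
\sum_{a,D}\frac1{aD}\le\prod_{x^\eta\le p\le2x}\Big(1+\frac1p\Big)^2\ll1 .
$$
Therefore only $O(x/(\log x)^{k+1})$ of the remaining $n$ admit a divisor $d$ as above. Comparing this with \eqref{e:lowerN}, we obtain the assertion.
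\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:half}]
Combine Propositions~\ref{p:two} and~\ref{p:div}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:typical}]
By Propositions~\ref{p:typical} and~\ref{p:div}, for large $K$ we have $c(k)\le(2K)^{-\theta}\le k^{-\theta}$ for all but at most $\vep K$ integers $k\in(K,2K]$. It remains to sum over dyadic intervals.
\end{proof}

\section{Appendix}
Here we state the known results used above.

\medskip\noindent\textbf{Primes in short intervals.}
By Ingham's theorem \cite{In}, for large $x$ and $x^{2/3}\le y\le x/2$,
\begin{equation}\label{NT:ingham}
\pi(x)-\pi(x-y)\ge\frac y{2\log x}.
\end{equation}

\medskip\noindent\textbf{Integers with bounded prime factors.}
Tijdeman \cite{Ti} proved that for each $R$ there is an effectively computable $C(R)$ such that, if $3\le a<b$ and $P^+(ab)\le R$, then
\begin{equation}\label{NT:tijdeman}
b-a>\frac a{(\log a)^{C(R)}}.
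\end{equation}

\medskip\noindent\textbf{Multiplicative functions in short intervals.}
The following is a special case of \cite[Theorem 1]{Ma-Ra}. Fix $\lambda\in(0,1)$ and $\xi>0$, and let $L=\lfloor K^\lambda\rfloor$. Uniformly over multiplicative functions $f:\N\to[-1,1]$, all but $o(K)$ integers $k\in(K,2K]$ satisfy
\begin{equation}\label{NT:MR}
\Big|\frac1L\sum_{k-L<m\le k}f(m)-\frac1K\sum_{K<m\le2K}f(m)\Big|\le\xi .
\end{equation}

\medskip\noindent\textbf{The fundamental lemma of the sieve.}
The following is a consequence of \cite[Lemma 6.3]{Iw-Ko}. For each $k$ there is $\kappa=\kappa(k)\ge1$ with this property. Let $z\ge2$, let $w$ run over the square-free integers composed of primes $p\in(k,z)$, and let $g$ be a multiplicative function with $(1-1/p)(1-k/p)\le1-g(p)\le1$ for these primes. Consider a finite family of integers in which $g(w)X+r_w$ members are divisible by $w$, where $X>0$. Then the number $\mathcal S$ of members with no prime factor in $(k,z)$ satisfies
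\begin{equation}\label{NT:sieve}
|\mathcal S-XV|\le\frac12XV+\sum_{w\le z^\kappa}|r_w|,\qquad V:=\prod_{k<p<z}(1-g(p)).
\end{equation}

\medskip\noindent\textbf{Complete exponential sums.}
Let $\psi\in\mathbb F_p(X)$ be nonzero, vanish at infinity, and have at most $m$ poles, all simple. Then Weil's bound \cite{We}, see also \cite{Mo-Mo}, gives
\begin{equation}\label{NT:weil}
\sum_{X\in\mathbb F_p,\ \psi(X)\ne\infty}e(\psi(X)/p)\ll_m\sqrt p .
\end{equation}

\end{document}
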